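\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EXP}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\slope}{sl}

\title{The stochastic sea of a long random composition of surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\dots,f_s$ be smooth diffeomorphisms of a closed connected surface that preserve an area form. Suppose that their random iteration is uniformly expanding on average, with Lyapunov exponent $\lambda$. Draw $n$ of these maps independently and let $F$ be their composition. We prove that, with probability at least $1-e^{-\alpha n}$, the deterministic map $F$ is nonuniformly hyperbolic and Bernoulli on an invariant set of area at least $1-e^{-\alpha n}$. Its metric entropy is almost surely asymptotic to $\lambda n$. We also prove that correlations of H\"older observables under $F^m$ are exponentially small in $n$ for all $m\ge1$. Dolgopyat, Fayad and Okunev obtained this bound for $m\le e^{\alpha n}$. The maps $f_i$ are not perturbed and are not assumed to be generic.
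\end{abstract}

\maketitle

\section{Introduction}
A long random composition of area-preserving maps, once chosen, is a single deterministic map, and it is known to look chaotic for a long time. We ask whether it is chaotic for all time: does it have positive metric entropy, and does one ergodic component fill most of the surface? We show that the answer to both questions is yes.

\subsection{Setting and results}
Throughout, $M$ is a closed connected oriented Riemannian surface whose area $\vol$ has total mass one. The maps $f_1,\dots,f_s$ are $C^\infty$ diffeomorphisms preserving the area form. Symbols $\omega_i\in\{1,\dots,s\}$ are drawn independently with positive probabilities $p_1,\dots,p_s$, and $f^k_\omega=f_{\omega_k}\circ\dots\circ f_{\omega_1}$. Our only dynamical hypothesis is \emph{uniform expansion on average}: for some $n_0$ and $\lambda_0>0$,
\begin{equation}\label{e:eoa}
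\EXP\ln|D_xf^{n_0}_\omega v|\ge n_0\lambda_0\qquad\text{for all }x\in M\text{ and all unit vectors }v\in T_xM.
\end{equation}
Let $\lambda=\lim_k\frac1k\EXP\int\ln\|D_xf^k_\omega\|\,d\vol\ge\lambda_0$ be the Lyapunov exponent of the random system. We study the iterates of $F=f^n_\omega$.

\begin{thm}[Stochastic sea]\label{t:sea}
Assume \eqref{e:eoa}. For every $\eps\in(0,\lambda)$ there is $\alpha>0$ such that, for all large $n$, the following holds with probability at least $1-e^{-\alpha n}$. The map $F=f^n_\omega$ has an invariant set $S$ with
\[
\vol(S)\ge1-e^{-\alpha n}
\]
on which it is Bernoulli with respect to the normalized area. The top Lyapunov exponent of $F$ on $S$ and the metric entropy $h_{\vol}(F)$ both lie in $[(\lambda-\eps)n,(\lambda+\eps)n]$.
\end{thm}

\begin{thm}[Mixing estimate at all times]\label{t:mix}
Assume \eqref{e:eoa} and let $\beta\in(0,1)$. There is $\alpha>0$ such that, for all large $n$, the following holds with probability at least $1-e^{-\alpha n}$. For every $m\ge1$ and all $\phi,\psi\in C^\beta(M)$,
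\begin{equation}\label{e:mix}
\left|\int(\phi\circ F^m)\,\psi\,d\vol-\int\phi\,d\vol\int\psi\,d\vol\right|
\le\|\phi\|_{C^\beta}\left(e^{-\alpha n}\|\psi\|_{C^0}+e^{-\alpha nm}\|\psi\|_{C^\beta}\right).
\end{equation}
\end{thm}

We record two consequences.

\begin{cor}[Entropy]\label{c:entropy}
For almost every infinite sequence $\omega$, we have $h_{\vol}(f^n_\omega)/n\to\lambda$. In particular, every tuple satisfying \eqref{e:eoa} generates a semigroup that contains maps of positive metric entropy.
\end{cor}

\begin{cor}[Law of Large Numbers]\label{c:lln}
Let $\phi$ be H\"older with zero mean. If $N_n\to\infty$ at any rate, then $N_n^{-1}\sum_{m<N_n}\phi\circ F^m\to0$ in probability as $n\to\infty$.
\end{cor}

\begin{rem}
The exceptional probability cannot in general be less than exponentially small, since \eqref{e:eoa} allows one of the $f_i$ to be the identity. We do not claim that $F$ is ergodic: the theorems leave room for small elliptic islands.
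\end{rem}

\subsection{Relation to previous works}
DeWitt and Dolgopyat \cite{dWD} proved that \eqref{e:eoa} implies exponential mixing of the random iteration. Dolgopyat, Fayad and Okunev \cite{DFO} introduced the periodic problem and proved a mixing estimate and limit theorems for $m\le e^{\alpha n}$. They discard every orbit that meets a nonhyperbolic set of area $e^{-\alpha n}$, so their argument gives no information on the entropy or the ergodic components of $F$. Theorem~\ref{t:mix} removes the time restriction from their mixing estimate. They need only $C^2$ maps, while our proof uses more derivatives, and we do not extend their Central Limit Theorem.

The obstacle to positive entropy is that one visit to a small nonhyperbolic set may undo an arbitrarily long period of expansion. For a long time this could be avoided only by special constructions or perturbations \cite{Ka,BT}, or by fresh noise at each step \cite{BXY}. Recently OpenAI \cite{OA} proved that the standard map has positive metric entropy for all large parameters, and Slijep\v cevi\'c \cite{Sl} determined this entropy up to a bounded error. These papers combine three ingredients: a bound on the area of long cancellations, a product estimate across a stretch of fast growth, and a balance of the loss of growth over all time scales. We take this plan from them. Proposition~\ref{p:product} is a version of their bridge estimate. Lemma~\ref{l:boot} is an inequality of the kind proved in \cite{Sl}, although we obtain it by a different argument.

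The main new point is the bound on cancellations. In \cite{OA}, a cancellation is examined at pairs of past and future times with equal expansion. This leads to an identity between a polynomial and reciprocal cosines, which is then shown to be false. We use the same pairs of times, but there is no formula for our maps, and the $n$ random symbols have to serve at all time scales. We show that a cancellation forces the fine structure of the stable field along one part of the word to agree with that of the unstable field along another part. We then prove that, apart from two rigid cases, this fine structure carries a definite amount of information about the word. Two independent parts of the word therefore rarely agree.

To describe the fine structure we adapt the templates of Tsujii \cite{Ts} and Tsujii--Zhang \cite{TZ}. For Anosov systems, a related invariant is the cocycle of Hurder and Katok \cite{HK}. The passage from hyperbolicity to mixing in Section~\ref{s:mix} follows \cite{DFO}.

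\subsection{Applications and related settings}
The theorems apply to every smooth tuple for which \eqref{e:eoa} has been verified. We mention two classes.

\medskip
\noindent\textbf{Perturbations of rotations.}
Let $R_1,\dots,R_s$ generate a dense subgroup of $\mathrm{SO}(3)$, and let the $f_i$ be sufficiently $C^\infty$-small area-preserving perturbations of the $R_i$. By Dolgopyat and Krikorian \cite{DK}, either the $f_i$ are simultaneously conjugate to rotations or \eqref{e:eoa} holds. So either the whole group is conjugate to a group of rotations, or most long words are Bernoulli on almost all of the sphere.

\medskip
\noindent\textbf{Periodic stirring.}
Potrie \cite{Po} showed that every nonempty open set of smooth area-preserving diffeomorphisms carries a finitely supported law satisfying \eqref{e:eoa}. Chung \cite{Ch} verified \eqref{e:eoa} for discrete random perturbations of the standard map. If the $f_i$ are viewed as elementary stirring motions, Theorem~\ref{t:mix} says that a typical long protocol, repeated forever, keeps the fluid mixed at an exponentially small scale at the end of every period.

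\subsection{Plan of the paper}
Section~\ref{s:props} states Propositions~\ref{p:pesin}--\ref{p:cancel} and the tools we need. We derive Theorem~\ref{t:mix} from Proposition~\ref{p:pesin} in Section~\ref{s:mix}, and Theorem~\ref{t:sea} and the corollaries in Section~\ref{s:sea}. Section~\ref{s:pesin} deduces Proposition~\ref{p:pesin} from the other three propositions, which are proved in Sections~\ref{s:product}--\ref{s:cancel}. Appendix~\ref{app} contains the proofs of the tools.

\section{Main propositions}\label{s:props}
Let $\Sigma=\{1,\dots,s\}^{\Z}$, with the shift $\sigma$ and the Bernoulli measure $\PP$. The \emph{past} of a word $\omega\in\Sigma$ is $(\omega_i)_{i\le0}$ and its \emph{future} is $(\omega_i)_{i\ge1}$. On the compact metric space $Z=\Sigma\times M$ let $T(\omega,x)=(\sigma\omega,f_{\omega_1}x)$. For $z=(\omega,x)$ and $j\in\Z$ write
\[
T^jz=(\sigma^j\omega,f^j_\omega x),\qquad A^j(z)=D_xf^j_\omega .
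\]
Let $\PP_n$ be the law of the $n$-periodic word with independent symbols $\omega_1,\dots,\omega_n$. Both $\mu=\PP\otimes\vol$ and $\mu_n=\PP_n\otimes\vol$ are $T$-invariant. Fix $\Lambda\ge1$ with $\|Df_i\|\le e^\Lambda$ for all $i$. The constants $C,c>0$ never depend on $n$ or $\omega$, and $n$ is always large.

A set depending on $n$ is \emph{rare} if its $\mu_n$-measure is exponentially small in $n$. By Markov's inequality, for $\omega$ outside a set of exponentially small probability, the fibers of a rare set over all shifts of $\omega$ have exponentially small area.

Both theorems follow from the existence of a large Pesin set for infinite time.

\begin{prop}\label{p:pesin}
For every $\eps>0$, all $z$ outside a rare set satisfy
\begin{equation}\label{e:pesin}
\big|\ln\|A^j(z)\|-\lambda|j|\big|\le\eps(n+|j|)\qquad\text{for all }j\in\Z .
\end{equation}
\end{prop}

To prove it we study orbit segments that resemble those of the random system. Measures on $Z$ are compared in the norm dual to the Lipschitz norm.

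\begin{defn}
A point $z\in Z$ is \emph{$(\delta,N)$-equidistributed} if $N\ge1/\delta$ and the empirical measure of $z,Tz,\dots,T^{N-1}z$ is within $\delta$ of $\mu$. A unit vector $v$ at such a point is \emph{$(\delta,N)$-typical} if $|A^N(z)v|\ge e^{(\lambda-\delta)N}$. The point $z$ is \emph{$(\delta,N)$-typical} if it carries such a vector. The \emph{backward} notions are defined with $T^{-1}$ in place of $T$.
\end{defn}

The two ends of a typical segment are independent up to a constant factor. This holds for every word.

\begin{prop}\label{p:product}
There are $\delta,C>0$ such that the following holds for all $\omega\in\Sigma$ and all $N$. Let $X$ be the set of $x$ for which $(\omega,x)$ is $(\delta,N)$-typical. For bounded measurable $g,h\ge0$,
\[
\int_Xg\cdot(h\circ f^N_\omega)\,d\vol\le C\int g^*\,d\vol\int h^*\,d\vol ,
\]
where $g^*(x)$ is the supremum of $g$ on the open ball of radius $e^{-\lambda N/4}$ about $x$.
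\end{prop}

\subsection{Tools}
We use four known consequences of \eqref{e:eoa}.
\begin{enumerate}
\item[(F1)] \cite[Theorem 1.1]{dWD} For almost every $\omega$, correlations of H\"older functions under $f^k_\omega$ decay exponentially. Hence $T$ and the two-point skew product on $\Sigma\times M\times M$ are ergodic.
\item[(F2)] \cite[Proposition 4.14]{dWD} Let $v\in T_xM$ be a unit vector and $k\ge C|\ln r|$. With probability at least $1-Cr^c$, the most contracted direction of $D_xf^k_\omega$ exists and makes an angle at least $r$ with $v$.
\item[(F3)] \cite[Proposition 7.7]{dWD}, in the form of \cite[Corollary 2.6]{DFO}. There is $\alpha_1=\alpha_1(\beta)>0$ such that the following holds for all large $k$. Let $\nu$ be a probability measure on a curve with length in $[e^{-R},1]$ and curvature at most $e^R$, and let the logarithm of its density be $e^R$-Lipschitz. With probability at least $1-e^{-\alpha_1k}$, we have $|\int\phi\circ f^k_\omega\,d\nu-\int\phi\,d\vol|\le e^{R-\alpha_1k}\|\phi\|_{C^\beta}$ for all $\phi$.
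\item[(F4)] \cite[Theorem 1.1]{dWD2} The operator $\mathcal G\phi=\sum p_i\,\phi\circ f_i$ has essential spectral radius less than one on an $L^2$-Sobolev space of small positive order. (The hypothesis there is expansion of covectors, which is equivalent to \eqref{e:eoa} for area-preserving surface maps.)
\end{enumerate}
The next three lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{l:ld}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] The points that are not $(\eps,k)$-equidistributed have $\mu$-measure exponentially small in $k$.
\item[(b)] Let $v(x)$ be a measurable unit vector field. The points at which $\ln\|A^k\|$ or $\ln|A^kv|$ differs from $\lambda k$ by more than $\eps k$ have $\mu$-measure exponentially small in $k$.
\item[(c)] There is $c_0\in(0,\min(1,\lambda))$ such that $\PP(|D_xf^k_\omega v|\le2)\le Ce^{-c_0k}$ for all $k$, all $x$ and all unit vectors $v\in T_xM$.
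\end{enumerate}
Parts (a) and (b) also hold for $\mu_n$, uniformly in $n\ge2k$.
\end{lem}

We fix for the whole paper
\[
\theta_0=\frac{c_0}{1000\Lambda},\qquad\eps_0=\frac{\theta_0\lambda}{10}.
\]
Given a unit vector $v$ at $z$, put $a_i=|A^i(z)v|$. A time $j$ is \emph{$H$-tempered} on an interval containing $j$ if, for all $i$ in this interval,
\begin{equation}\label{e:temp}
|\ln(a_i/a_j)-\lambda(i-j)|\le H+\eps_0|i-j|.
\end{equation}

\begin{lem}\label{l:temp}
For every $\theta>0$ there are $H,\delta>0$ such that, for a $(\delta,N)$-typical vector, all but $\theta N$ times are $H$-tempered on $[0,N]$. If instead $z$ is $(\delta,N)$-equidistributed and $a_N\le e^{-(\lambda-\delta)N}$, the same holds with $-\lambda$ in place of $\lambda$ in \eqref{e:temp}.
\end{lem}

Cover $M$ by finitely many small coordinate discs, each compactly contained in a larger one. Foliate each larger disc by parallel segments in three different directions. These segments, parametrized by arclength on subintervals of $[0,1]$, are called \emph{coordinate curves}, and we base them only at points of the smaller discs. Given two linear maps on $T_xM$, some coordinate curve through $x$ has a tangent vector that each of the two maps stretches by at least $c$ times its norm.

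\begin{lem}\label{l:curve}
Let $\gamma$ be a coordinate curve or a unit speed geodesic. Let $j$ be $H$-tempered on $[0,j]$ for the vector $\gamma'(t)$ at $z=(\omega,\gamma(t))$. For $0\le i\le j$ put
\[
\gamma_i(u)=f^i_\omega\gamma(t+u/a_j),\qquad\Theta_i=e^{H+\eps_0(j-i)},\qquad r_i=e^{-\lambda(j-i)},
\]
and call $\Gamma=\gamma_j$ the \emph{rescaled image} of $\gamma$.
\begin{enumerate}
\item[(a)] If $|u|\Theta_i^7r_i\le c$, then in the exponential chart at $\gamma_i(0)$,
\[
|\gamma_i'(u)-\gamma_i'(0)|\le\tfrac12|\gamma_i'(0)|,\qquad|\gamma_i^{(p)}(u)|\le C\Theta_i^{5p-4}r_i^p\quad(1\le p\le5).
\]
In particular, this holds for all $i$ when $|u|\le u_H:=ce^{-7H}$.
\item[(b)] Let $\tilde\gamma$ be another such curve through $\gamma_{j-k}(0)$, for which $k$ is $H$-tempered on $[0,k]$ under the word $\sigma^{j-k}\omega$. For one of its two orientations, its rescaled image satisfies $\dist(\Gamma(u),\tilde\Gamma(u))\le Ce^{10H-\lambda k/3}$ for $|u|\le u_H$.
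\end{enumerate}
\end{lem}

The last two lemmas also hold for $T^{-1}$, with the same proofs.

\subsection{Templates}
We recall some Pesin theory for $(T,\mu)$; see \cite{LQ,BRH,KS}. Almost every $z$ has a splitting $E^u\oplus E^s$ with exponents $\pm\lambda$, and leaves $W^u$, $W^s$. Both laminations are absolutely continuous. Unstable objects depend only on $x$ and the past, and stable objects only on $x$ and the future.

Each nonzero vector $v$ tangent to an unstable leaf determines an \emph{affine parametrization} $\Phi=\Phi_v\colon\R\to W^u$. It is characterized by
\begin{equation}\label{e:affine}
\Phi'(0)=v,\qquad\lim_{k\to\infty}\frac{|(f^{-k}_\omega\Phi)'(u)|}{|(f^{-k}_\omega\Phi)'(0)|}=1\quad\text{for all }u.
\end{equation}
Two such parametrizations of one leaf differ by an affine map, and the dynamics preserves this class of parametrizations. The conditional measures of area on unstable leaves are proportional to $du$.

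Consider a sequence of rescaled images as in Lemma~\ref{l:curve}, with $H$ fixed and $j\to\infty$. Suppose that $T^jz$ converges to a point $z_\infty$ at which the objects above are defined, and that $\Gamma'(0)\to v$. Then
\begin{equation}\label{e:conv}
v\in E^u(z_\infty)\qquad\text{and}\qquad\Gamma\to\Phi_v\quad\text{in }C^4_{\rm loc}(\R).
\end{equation}
Indeed, on a bounded interval Lemma~\ref{l:curve}(a) applies to all but the last boundedly many $i$, so the curves $\Gamma$ are bounded in $C^5$ there. By the same estimates, any limit curve is contracted exponentially in the past and satisfies \eqref{e:affine}. Taking geodesics tangent to $E^u$ in the remote past, we also see that the preimages of $\Phi_v$ obey the bounds of Lemma~\ref{l:curve}(a) for some $H$.

For a vector $v\ne0$ and a transverse line $V=\R w$ define the \emph{slope}
\[
\slope(v,V)=\frac{\langle v,w\rangle}{|v|^2\,(v\wedge w)} .
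\]
If $v\wedge w=1$, then $w=\slope(v,V)\,v+v^\perp/|v|^2$. Since $f_i$ preserves the area form, it follows that
\[
\slope(Df_i\,v,Df_i\,V)=\slope(v,V)+g_i(v),
\]
where $g_i$ is smooth and homogeneous of degree $-2$ on nonzero tangent vectors. In the notation of Lemma~\ref{l:curve}, a line $V$ at $\gamma(t+u/a_j)$ therefore satisfies
\begin{equation}\label{e:slope}
\slope(\Gamma'(u),A^jV)-B_\Gamma(u)=\slope(\gamma_0'(u),V),\qquad B_\Gamma(u)=\sum_{i<j}g_{\omega_{i+1}}(\gamma_i'(u)).
\end{equation}
Where Lemma~\ref{l:curve}(a) applies, the third derivative of the $i$-th term is at most $C(\Theta_i/r_i)^2(\Theta_i^7r_i)^3=C\Theta_i^{23}r_i$. This decays exponentially in $j-i$. For an affine parametrization $\Phi$, we can thus sum the third derivatives over the whole past. This defines a function $B_\Phi$ modulo the space $\mathcal Q$ of polynomials of degree at most two. In the situation of \eqref{e:conv}, we have $B_\Gamma'''\to B_\Phi'''$ locally uniformly.

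\begin{defn}
Let $v\ne0$ be tangent to an unstable leaf of $\omega$, and let $\Phi=\Phi_v$. The \emph{template} $\tau(\omega,v)$ is the class modulo $\mathcal Q$ of the function
\[
u\mapsto\slope\big(\Phi'(u),E^s(\omega,\Phi(u))\big)-B_\Phi(u).
\]
The same construction for $T^{-1}$ gives the template $\tau^-(\omega,v)$ of a stable vector $v$.
\end{defn}

Templates lie in $L^0(\R)/\mathcal Q$, where $L^0(\R)$ has the topology of local convergence in measure. This is a separable metrizable space, on which affine maps $g$ act continuously by $g^*\tau=(g')^{-2}\,\tau\circ g$. By construction,
\begin{equation}\label{e:equiv}
\tau\big(\omega,(\Phi_v\circ g)'(0)\big)=g^*\tau(\omega,v),\qquad\tau(\sigma\omega,Df_{\omega_1}v)=\tau(\omega,v).
\end{equation}
The next proposition says that, unless the system is rigid, the template and the unstable leaf determine the point and its stable direction.

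\begin{prop}\label{p:tri}
At least one of the following holds.
\begin{enumerate}
\item[(A)] Some measurable line field is invariant under all the $f_i$, almost everywhere.
\item[(B)] There is $C$ with $\|D_xf^k_\omega\|\le C\|D_yf^k_\omega\|$ for all $x,y,k,\omega$.
\item[(C)] There is a set $Z_0$ of full $\mu$-measure with the following property. Let $(\omega,x),(\tilde\omega,\tilde x)\in Z_0$ have the same past and the same unstable leaf. If $\tau(\omega,v)=\tau(\tilde\omega,\tilde v)$ for some nonzero unstable vectors $v$ at $x$ and $\tilde v$ at $\tilde x$, then $x=\tilde x$ and $E^s(\omega,x)=E^s(\tilde\omega,x)$.
\end{enumerate}
\end{prop}

In cases (A) and (B), Proposition~\ref{p:pesin} is easy. In case (C), long cancellations are exponentially unlikely at every time scale.

\begin{prop}\label{p:cancel}
Assume (C). There are $\delta>0$ and sets $\cB_n\subset Z$, whose $e^{-3\Lambda n}$-neighborhoods in the variable $x$ are rare, such that the following holds. Let $\omega$ be $n$-periodic and $N\ge n^2$. The set of $x$ for which $z=(\omega,x)$ satisfies the three conditions below has area at most $Ce^{-\delta N}$:
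\begin{itemize}
\item $z$ is forward and backward $(\delta,N)$-equidistributed;
\item $T^jz\in\cB_n$ for at most $\delta N$ values of $j\in[-N,N]$;
\item some unit vector $w$ satisfies $|A^N(z)w|\le e^{-(\lambda-\delta)N}$ and $|A^{-N}(z)w|\le e^{-(\lambda-\delta)N}$.
\end{itemize}
\end{prop}

\section{Mixing argument}\label{s:mix}
\begin{proof}[Proof of Theorem~\ref{t:mix}]
We may assume that $\int\phi\,d\vol=0$. Put $k=\lfloor\lambda n/(100\Lambda)\rfloor$, $k_1=\lfloor n/2\rfloor$, $J=mn-k$ and $H=\eps n$, with $\eps$ small. Choose measurably a coordinate curve through each point of $M$.

\emph{Reference curves.} Consider the $k_1$ symbols that precede the last $k$ symbols of a period. For $y\in M$, pull $y$ back by these $k_1$ maps, take the chosen curve there, and let $\tilde\Gamma_y$ be its rescaled image at $y$. By Lemma~\ref{l:ld}(b), the time $k_1$ is $H$-tempered outside a rare set of $(\omega,y)$. In that case Lemma~\ref{l:curve}(a) shows that (F3) applies, with $R=7H+C$, to the normalized measure $du$ on each of $\tilde\Gamma_y([0,u_H])$ and $\tilde\Gamma_y([-u_H,0])$. These curves are independent of the last $k$ symbols. Hence, outside a rare set, the averages of $\phi\circ f^k_{\sigma^{-k}\omega}$ over both are at most $Ce^{7H-\alpha_1k}\|\phi\|_{C^\beta}$ in absolute value, for every $\phi$.

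\emph{The time $J$ is tempered.} Let $\mathcal P$ be the set where \eqref{e:pesin} holds with a constant $\eps'\ll\min(\eps,\eps_0)$. Let $V_i$ be a most contracted direction of $A^i(z)$. Since $\angle(V_i,V_{i+1})\le C\|A^i\|^{-2}$, on $\mathcal P$ we have
\begin{equation}\label{e:angles}
\angle(V_i,V_{i'})\le Ce^{-2\lambda i+2\eps'(n+i)}\qquad(0\le i\le i'),
\end{equation}
and likewise for negative times.

Let $v$ be the tangent vector of a coordinate curve at $x$. Suppose that $z\in\mathcal P$, $T^Jz\in\mathcal P$ and $a_{k_1}\ge e^{\lambda k_1-\eps'n}$. Then $\angle(v,V_{k_1})\ge e^{-3\eps'n}$, and \eqref{e:angles} gives $a_J\ge e^{-5\eps'n}\|A^J\|$. The vector $A^Jv$ therefore makes an angle at most $Ce^{5\eps'n}\|A^J\|^{-2}$ with the most contracted direction of $A^{-J}(T^Jz)$. By \eqref{e:angles} at $T^Jz$, its angle with the most contracted direction of $A^{-i}(T^Jz)$ is at most $Ce^{-2\lambda i+7\eps'(n+i)}$ for $0\le i\le J$. So
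\[
|\ln(a_{J-i}/a_J)+\lambda i|\le9\eps'(n+i),
\]
and $J$ is $H$-tempered on $[0,J]$.

\emph{Conclusion.} Using a smooth partition of unity, we may work with one family of coordinate curves. Call $x$ good if it satisfies the assumptions just made and the reference curves at $y=f^J_\omega x$ have the properties above. After we exclude an exponentially unlikely set of words, independent of $m$, the points that are not good have area at most $e^{-\alpha'n}$ for every $m$.

Let $x=\gamma(t)$ be good. By Lemma~\ref{l:curve}(b), the rescaled image of $\gamma$ at time $J$ is within $Ce^{10H-\lambda k_1/3}$ of $\tilde\Gamma_y$, up to orientation. The last $k$ maps increase this distance by a factor at most $e^{\lambda n/100}$. So, for small $\eps$ and $\alpha'$, the average of $\phi\circ F^m\circ\gamma$ over $I_t=[t,t+u_H/a_J)$ is at most $e^{-\alpha'n}\|\phi\|_{C^\beta}$ in absolute value. Also $|I_t|\le e^{-\lambda nm/2}$.

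Any compact set of good parameters is covered by finitely many disjoint intervals $I_t$, chosen from left to right. On each of them, $\psi$ times the smooth density of the measure oscillates by at most $Ce^{-\beta\lambda nm/2}\|\psi\|_{C^\beta}$. Summing over the intervals and integrating over the curves, we bound the correlation by
\[
C\|\phi\|_{C^\beta}\big(e^{-\alpha'n}\|\psi\|_{C^0}+e^{-\beta\lambda nm/2}\|\psi\|_{C^\beta}\big).\qedhere
\]
\end{proof}

\section{The Bernoulli component and the corollaries}\label{s:sea}
\begin{proof}[Proof of Theorem~\ref{t:sea}]
Take $H,\delta$ from Lemma~\ref{l:temp} with $\theta=1/200$, and assume $\delta<\eps$. For an $n$-periodic $\omega$, let $X$ be the set of $x$ such that $\lim_j\frac1j\ln\|A^j(\omega,x)\|$ is within $\delta/2$ of $\lambda$, and the limiting empirical measure of $(\omega,x)$ is within $\delta/2$ of $\mu$. This set is $F$-invariant.

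The first condition holds outside a rare set by Proposition~\ref{p:pesin}. The second holds if the orbit visits with small frequency the rare set of points that are not $(\delta/4,\lfloor n/2\rfloor)$-equidistributed. By Markov's inequality, it too fails only on a rare set. We may therefore assume that $\vol(X)\ge1-e^{-\alpha n}$, and that \eqref{e:mix} holds, with $\beta=1/2$, for all shifts of $\omega$. The exponent of $F$ is everywhere between $0$ and $\Lambda n$, so Pesin's entropy formula gives $|h_{\vol}(F)-\lambda n|\le\eps n$.

By Pesin's spectral decomposition \cite{Pe,BP}, the set $X$ is, mod $0$, a countable disjoint union of \emph{pieces} of positive area. The pieces are permuted by $F$, and each is a Bernoulli component of some power of $F$.

Let $P_j\subset M$ be the set of $y$ for which there is a splitting $E^u\oplus E^s$ at $(\sigma^j\omega,y)$ with
\[
\big|\ln\|A^i|_{E^u}\|-\lambda i\big|\le H+\eps_0|i|,\qquad\big|\ln\|A^i|_{E^s}\|+\lambda i\big|\le H+\eps_0|i|\qquad(i\in\Z).
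\]
By Lemma~\ref{l:temp} and the ergodic theorem, almost every $x\in X$ has $f^j_\omega x\in P_j$ for a set of $j$ of density at least $0.99$.

The $P_j$ are Pesin blocks with fixed constants for a sequence of maps with bounded $C^2$ norms. By the stable manifold theorem for such sequences \cite{BP}, there is $r>0$, independent of $n$ and $\omega$, such that the local stable and unstable manifolds of any two $r$-close points of $P_j$ cross transversally. We apply the Hopf argument to a common power of the period map. It shows that a set of diameter less than $r$ can meet $P_j\cap f^j_\omega(Y)$ in positive area for at most one piece $Y$.

Suppose that $Y$ and $Y'$ are disjoint finite unions of pieces, both of area at least $e^{-\alpha n/2}$. For some $j$, the set $P_j$ contains at least $90\%$ of each of $f^j_\omega Y$ and $f^j_\omega Y'$. These two sets are invariant under some power $q$ of $f^n_{\sigma^j\omega}$. Approximate their indicators in $L^1$ by smooth functions $0\le\psi\le1$, and let $m\to\infty$ along multiples of $q$ in \eqref{e:mix}. We find that the average of any $\phi$ over either set is within $e^{-\alpha n/2}\|\phi\|_{C^{1/2}}$ of $\int\phi\,d\vol$.

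Fix a finite partition of $M$ into sets of diameter less than $r$ with null boundaries. For large $n$, the elements that meet $P_j\cap f^j_\omega Y$ in positive area have total area at least $0.8$. The same holds for $Y'$. Some element meets both sets, a contradiction.

So no such $Y,Y'$ exist. It follows that some piece $S$ has area at least $e^{-\alpha n/2}$, and that all other pieces together have area at most $e^{-\alpha n/2}$. Since $\vol(S)>1/2$, this piece is $F$-invariant, and $F$ is Bernoulli on it. Decreasing $\alpha$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:entropy} and~\ref{c:lln}]
The first follows from Theorem~\ref{t:sea} and the Borel--Cantelli lemma. For the second, when \eqref{e:mix} holds the variance of the average is $O(N_n^{-1}+e^{-\alpha n})$.
\end{proof}

\section{Constructing the Pesin set}\label{s:pesin}
\subsection{Finite concatenations and the rigid cases}
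For a fixed $z$, the number $d_0(a,b)=\ln\|A^{b-a}(T^az)\|$ is half the hyperbolic distance between the conformal structures on $T_xM$ pulled back from times $a$ and $b$. So the Gromov products $(a|b)_o=\frac12(d_0(o,a)+d_0(o,b)-d_0(a,b))$ satisfy
\begin{equation}\label{e:gromov}
(a|b)_o\ge\min\{(a|i)_o,(i|b)_o\}-C.
\end{equation}
Call $z$ \emph{$\theta$-regular} if it is $(\theta,\lfloor n/2\rfloor)$-equidistributed and
\begin{equation}\label{e:regular}
\big|\ln\|A^k(z)\|-\lambda k\big|\le\theta n\qquad\text{for }0\le k\le n/2 .
\end{equation}
By Lemma~\ref{l:ld}, the points that are not $\theta$-regular form a rare set. Its $e^{-3\Lambda n}$-neighborhood in $x$ is also rare, since it contains no $\theta/2$-regular point.

\begin{lem}\label{l:concat}
Let $\theta$ be small, and let $T^iz$ satisfy \eqref{e:regular} for all $i\in[a,b]$. Then
\[
|d_0(a,b)-\lambda(b-a)|\le C\theta(n+b-a),\qquad(a|b)_i\le Cn\quad\text{for all }i\in[a,b].
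\]
\end{lem}
\begin{proof}
We may assume that $b-a>n/2$. Choose $a=t_0<\dots<t_r=b$ with gaps between $n/10$ and $n/4$. Then $(t_{k-1}|t_{k+1})_{t_k}\le2\theta n$. We claim that $(t_0|t_{k+1})_{t_k}\le2\theta n+C$. If this holds for $k-1$, then
\[
(t_0|t_{k-1})_{t_k}=d_0(t_{k-1},t_k)-(t_0|t_k)_{t_{k-1}}\ge\lambda n/20,
\]
and \eqref{e:gromov} gives the claim for $k$. Summing over $k$ proves the first estimate.

By symmetry $(t_r|t_{k+1})_{t_k}\ge\lambda n/20$, so $(t_0|t_r)_{t_k}\le2\theta n+2C$. Any $i$ at distance at least $n/2$ from $a$ and $b$ can be taken as one of the $t_k$. For other $i$ the second estimate is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pesin} in cases (A) and (B)]
Let $\theta\ll\eps$. In case (B), outside an exponentially unlikely set of words, there is a $\theta$-regular point over each shift of $\omega$. Then every point over these shifts satisfies \eqref{e:regular} with $2\theta$, and Lemma~\ref{l:concat} applies.

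In case (A), let $V$ be the invariant line field. By Lemma~\ref{l:ld}(b), the set where \eqref{e:regular} fails for $\|A^k\|$ or for $\|A^k|_V\|$ is rare. Apply the maximal ergodic inequality to $T^{\pm\lfloor n/2\rfloor}$. Outside a rare set, every initial segment of the orbit under either of these maps visits that set with frequency at most $\theta$. The upper bound in \eqref{e:pesin} now follows from subadditivity of $\ln\|A^k\|$, and the lower bound from additivity of $\ln\|A^k|_V\|$.
\end{proof}

\subsection{The deficit}
From now on assume (C). Choose $\delta$ much smaller than $\eps$ and than the constants called $\delta$ in Propositions~\ref{p:product} and~\ref{p:cancel}. Then choose $\theta\ll\delta^2$. In this section $C$ is independent of $\delta$ and $\theta$, while $C_\theta$ and $c_\theta$ may depend on both.

Let $\cB$ be the union of $\cB_n$ with the set of points that are not $\theta$-regular. Excluding an exponentially unlikely set of words, fix an $n$-periodic $\omega$ such that the $e^{-3\Lambda n}$-neighborhood of the fiber of $\cB$ over each shift of $\omega$ has area at most $e^{-3\alpha n}$. Put
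\[
L=n\lceil e^{\alpha n}\rceil,\qquad\eta_0=n/L,\qquad G=f^L_\omega .
\]
Let $B$ be the set of $x$ with $T^j(\omega,x)\in\cB$ for some $|j|\le L$. The function $\chi(x)=\max\{0,1-e^{4\Lambda L}\dist(x,B)\}$ equals $1$ on $B$ and vanishes outside a set of area $\eta_0$.

For the rest of the section, time is counted in iterates of $G$, and $\EXP$ denotes integration over $x$. Define
\[
d(a,b)=\frac{d_0(aL,bL)}{\lambda L},\qquad W(a,b)=\sum_{a\le i<b}\big(d(i,i+1)+\chi(G^ix)\big),
\]
\[
D(a,b)=W(a,b)-d(a,b),\qquad\bar D(a,b)=\frac{D(a,b)}{b-a}.
\]
We call $D$ the \emph{deficit}. Gromov products now refer to $d$, so the error in \eqref{e:gromov} becomes $C/L$. For $a\le i\le b$,
\begin{equation}\label{e:super}
D(a,b)=D(a,i)+D(i,b)+2(a|b)_i .
\end{equation}
Thus $D$ is nonnegative and superadditive. It is $C$-Lipschitz in the endpoints, and $\bar D\le C$. The number of $i\in[a,b)$ with $G^ix\in B$ is at most $D(a,b)$. By Lemma~\ref{l:concat},
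\begin{equation}\label{e:speed}
W(a,b)\ge0.9(b-a),\qquad|d(a,b)-(b-a)|\le C\theta(b-a)+CD(a,b),
\end{equation}
\begin{equation}\label{e:base}
D(-m,m)\le Cm\eta_0\quad\text{outside a set of area }2m\eta_0 .
\end{equation}

If $\bar D(0,m)\le\delta$, then $(\omega,x)$ is $(C\delta,mL)$-typical. This gives us two estimates.

First, let $I$ and $I'$ be intervals contained in the $3h$-neighborhoods of $a$ and $b$ respectively. As functions of $G^ax$ and $G^bx$, the deficits $\bar D(I)$ and $\bar D(I')$ are $e^{CLh}$-Lipschitz. Fix a large integer $p$ with $2^{-p}\le\theta$. If $b-a\ge2^{p-1}h$, Proposition~\ref{p:product} gives, for bounded Borel $g_1,g_2\ge0$,
\begin{equation}\label{e:bridge}
\EXP\big[g_1(\bar D(I))\,g_2(\bar D(I'))\,\mathbf 1_{\bar D(a,b)\le\delta}\big]\le C\,\EXP g_1^*(\bar D(I))\;\EXP g_2^*(\bar D(I')),
\end{equation}
where $*$ now denotes the supremum over the $e^{-Lh}$-neighborhood in $\R$.

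Second, let $\mathcal C_m$ be the set where $\bar D(-m,0)\le\delta$, $\bar D(0,m)\le\delta$ and $d(-m,m)\le\delta m$. On $\mathcal C_m$, the unit vector $w$ most contracted by $D_xG^{-m}$ satisfies $|D_xG^mw|\le e^{\lambda L\delta m}|D_xG^{-m}w|$. Hence Proposition~\ref{p:cancel} applies with $N=mL$, and
\begin{equation}\label{e:nc}
\vol(\mathcal C_m)\le Ce^{-cLm}.
\end{equation}

\subsection{Proof of Proposition~\ref{p:pesin} in case (C)}
\begin{lem}\label{l:boot}
Suppose that $\EXP\bar D(0,2^q)\le\eta\le c_\theta$. Then, outside a set of area $C_\theta(\eta_0+\eta^2)$,
\begin{equation}\label{e:good}
D(-m,0)\le\delta m\quad\text{and}\quad D(0,m)\le\delta m\qquad\text{for all }1\le m\le2^{q+1}.
\end{equation}
Moreover, $\EXP\bar D(0,2^{q+1})\le C_\theta(\eta_0+\eta^2)$. The constants do not depend on $q$.
\end{lem}
\begin{proof}
Put $D_k=\bar D(0,2^k)$ and $D_k'=\bar D(2^k,2^{k+1})$. These have the same law, and $D_{k+1}\ge(D_k+D_k')/2$. In particular $\EXP D_k\le\eta$ for $k\le q$.

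\emph{Step 1: the total oscillation over all scales is small.} Let $C_0$ bound $\bar D$, and let $\varphi(t)=4C_0t-t^2$. Since $\varphi'\ge2C_0$ on $[0,C_0]$,
\[
\varphi(D_{k+1})-\frac{\varphi(D_k)+\varphi(D_k')}2\ge\Big(D_{k+1}-\frac{D_k+D_k'}2\Big)^2+\frac{(D_k-D_k')^2}4 .
\]
The right side is half of $(D_{k+1}-D_k)^2+(D_{k+1}-D_k')^2$. Let $\Delta_k$ be the mean of this last expression. Telescoping gives $\sum_{k<q}\Delta_k\le C\eta$.

\emph{Step 2: intermediate deficits are summable.} Let $\rho(t)=\dist(t,\R\setminus[\theta/20,\delta])^2$ and $\pi_k=\EXP\rho(D_k)$. For $p\le k\le q$, let $I$ and $I'$ be the first and last subintervals of $[0,2^k]$ of length $2^{k-p}$. Then
\[
\rho(D_k)\le2\rho(\bar D(I))\,\mathbf 1_{\bar D(I')\ge\theta/40}\,\mathbf 1_{D_k\le\delta}+C_\theta\big((D_k-\bar D(I))^2+(D_k-\bar D(I'))^2\big).
\]
By \eqref{e:bridge} and Markov's inequality,
\[
\pi_k\le C_\theta\eta\big(\pi_{k-p}+e^{-L2^{k-p}}\big)+C_\theta\sum_{k-p\le i<k}\Delta_i .
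\]
For $k<p$ we use $\pi_k\le C\eta$. Sum over $k\le q$ and absorb the first term, which is possible when $c_\theta$ is small. This gives
\begin{equation}\label{e:pi}
\sum_{k\le q}\pi_k\le C_\theta\eta .
\end{equation}

\emph{Step 3: growth on one side.} Let $m_0$ be a large constant depending on $\theta$. We find a set $U$, with $\vol(M\setminus U)\le C_\theta(\eta_0+\eta^2)$, on which $D(-m_0,m_0)\le\theta$ and
\begin{equation}\label{e:oneside}
\min\{D(-m,0),D(0,m)\}\le C\theta m\qquad\text{for all }1\le m\le2^{q+1}.
\end{equation}
By \eqref{e:base} we may assume that $D(-m_0,m_0)\le\theta$, so only $m\ge m_0$ needs attention. Among integer intervals in $[-m,m]$, let $J=[a,b]$ maximize
\[
\theta|J|-D(J)-\tfrac12\dist(0,J).
\]
Comparison with $[-m_0,m_0]$ shows that $|J|\ge m_0$, $D(J)\le\theta|J|$ and $\dist(0,J)\le2\theta|J|$. Let $h=2^k$ satisfy $2^ph\le|J|<2^{p+1}h$. If $J$ comes within $h$ of $m$ or $-m$, then \eqref{e:oneside} holds for this $m$, by monotonicity and the Lipschitz property of $D$.

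Otherwise we may move either endpoint by $h$. Maximality gives
\[
D(a,b+h)\ge D(a,b)+\theta h,\qquad D(a,b-h)\ge D(a,b)-(\theta+\tfrac12)h .
\]
Inequality \eqref{e:gromov} for the four times $a,b-h,b,b+h$ reads
\[
d(a,b)+d(b-h,b+h)\le\max\{d(a,b+h)+d(b-h,b),\ d(a,b-h)+d(b,b+h)\}+C/L .
\]
Substituting $d=W-D$, we obtain
\[
D(a,b)+D(b-h,b+h)\ge\min\{D(a,b+h),\ D(a,b-h)+2W(b-h,b)\}-C/L .
\]
Hence $\bar D(b-h,b+h)\ge\theta/4$. In the same way $\bar D(a-h,a+h)\ge\theta/4$.

Suppose that $b$ is the endpoint farther from $0$; the other case is symmetric. Removing $[b-2h,b]$ from $J$ does not change $\dist(0,J)$, so maximality and \eqref{e:super} give $\bar D(b-2h,b)\le\theta$. Now slide this window to $[b-h,b+h]$. At each step $\bar D$ changes by at most $C/h$, which is less than $\theta/2$ when $m_0$ is large. So in some position $\bar D\in[\theta/4,\theta]$.

Move $a$, $b$ and the two windows to a grid of mesh $\lfloor c\theta h\rfloor$. We obtain an interval with $\bar D\le2\theta$, a window of length $2h$ near one end with $\bar D\ge\theta/8$, and a window of length $2h$ near the other end with $\bar D\in[\theta/8,2\theta]$. For a given $h$ there are at most $C_\theta$ such configurations, whatever $m$ is. By \eqref{e:bridge}, each occurs on a set of area at most $C_\theta\eta\,\pi_{k+1}$. Since $k+1\le q$, the total area is at most $C_\theta\eta^2$ by \eqref{e:pi}. Removing these sets defines $U$.

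\emph{Step 4: growth on both sides.} By the maximal ergodic inequality and \eqref{e:nc}, all $x$ outside a set of area $C_\theta(\eta_0+\eta^2)$ have two properties:
\begin{itemize}
\item for every $m\ge1$, at most $\theta m$ times $i\in[-m,m]$ have $G^ix\notin U$;
\item $G^ix\notin\mathcal C_{m'}$ whenever $m'\ge1$ and $|i|\le20m'/\delta$.
\end{itemize}
We show that $D(0,m)\le\delta m$ for such $x$; the other half of \eqref{e:good} is symmetric. Since $x\in U$, we may assume that $m\ge m_0$.

Let $i$ be the largest time in $[0,m]$ with $D(i-m,i)\le C\theta m$, where $C$ is the constant in \eqref{e:oneside}. If there is none, let $i=0$. Every later time $i'\le m$ with $G^{i'}x\in U$ has $D(i',i'+m)\le C\theta m$. Visits to $U$ have gaps at most $\theta m+1$, so
\[
D(0,i)+D(i,m)\le C\theta m .
\]
If $D(0,m)>\delta m$, then $(0|m)_i\ge\delta m/3$ by \eqref{e:super}. Put $m'=\lfloor\delta m/10\rfloor$. By \eqref{e:speed} we have $[i-m',i+m']\subset[0,m]$, and each of
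\[
d(i-m',i),\qquad d(i,i+m'),\qquad(i-m'\,|\,0)_i,\qquad(i+m'\,|\,m)_i
\]
is within $C\theta m$ of $m'$. Two applications of \eqref{e:gromov} give $(i-m'\,|\,i+m')_i\ge m'-C\theta m$. Thus $d(i-m',i+m')\le C\theta m$. Since $\theta\ll\delta^2$, this means that $G^ix\in\mathcal C_{m'}$, a contradiction.

\emph{Step 5: the mean deficit.} Suppose that $x\notin B$ satisfies \eqref{e:good}, and let $1\le b\le N=2^{q+1}$. For $1\le m<b$,
\[
(m\,|\,m+1)_0\ge d(0,m)-\tfrac12D(0,m+1)\ge0.9m .
\]
Downward induction on $m$, using \eqref{e:gromov}, gives $(m|b)_0\ge m/2$. In particular $(1|b)_0\ge1/2$. By Lemma~\ref{l:concat} we have $(-1|1)_0\le C\eta_0$, so \eqref{e:gromov} yields $(-1|b)_0\le C\eta_0$. For all other $x$ we have $(-1|b)_0\le C$. Finally, \eqref{e:super} gives
\[
D(0,N)=\sum_{0\le i<N}\chi(G^ix)+2\sum_{0<i<N}(i-1\,|\,N)_i .
\]
Integrating, and using the invariance of area, proves the last assertion.
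\end{proof}

Take $\eta=2C_\theta\eta_0$, where $C_\theta\ge1$ is the constant in Lemma~\ref{l:boot}. For large $n$ we have $\eta\le c_\theta$ and $C_\theta(\eta_0+\eta^2)\le\eta$. Since $\EXP\bar D(0,1)\le\eta_0$, the lemma applies for every $q$ by induction. So outside a set of area $\eta$, the inequalities in \eqref{e:good} hold for all $m\ge1$.

Together with \eqref{e:speed}, this gives $\big|\ln\|A^j\|-\lambda|j|\big|\le C\delta|j|$ for $|j|\ge L/\delta$. For $|j|\le L/\delta$, estimate \eqref{e:pesin} follows from Lemma~\ref{l:concat} outside a set of area $C\eta_0/\delta$. As $\eta_0\le e^{-\alpha n}$, Proposition~\ref{p:pesin} is proved.\qed

\section{Proof of Proposition~\ref{p:product}}\label{s:product}
For $x\in X$, choose coordinate curves through $x$ and $f^N_\omega x$ whose tangent vectors $v$ and $v'$ are stretched by at least $c\|A^N\|$ under $A^N$ and its inverse, respectively. Apply Lemma~\ref{l:temp} to $v$, and its backward version to $v'$. If $\delta$ is small, there are at least $N/6$ times $j\in[N/3,2N/3]$ such that $j$ is $H$-tempered for $v$ and $N-j$ is backward $H$-tempered for $v'$. Here $H$ is a fixed constant. Averaging over $j$, it suffices to bound the integral over the set $X_j$ of points for which a given $j$ and two given families of coordinate curves have this property.

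At time $j$, the images of $v$ and $v'$ make an angle at least $c$. Indeed, by \eqref{e:temp}, a bounded number of further maps doubles the first and halves the second. Let $a(x)$ and $a'(x)$ be the lengths of these two images. Label the curves of the two families by transverse coordinates $\xi$ and $\xi'$. Since area is preserved, the Jacobian of $x\mapsto(\xi(x),\xi'(f^N_\omega x))$ on $X_j$ is comparable to $|A^Nv\wedge v'|$, hence to $aa'$. By the area formula,
\begin{equation}\label{e:area}
\int_{X_j}g\cdot(h\circ f^N_\omega)\,d\vol\le C\iint\sum_x\frac{g(x)}{a(x)}\,\frac{h(f^N_\omega x)}{a'(x)}\,d\xi\,d\xi' ,
\end{equation}
where the sum is over $x\in X_j\cap\gamma_\xi$ with $f^N_\omega x\in\gamma_{\xi'}$.

Fix a small constant $r$. Around each $x\in X_j\cap\gamma_\xi$ take the interval of radius $r/a(x)$ in $\gamma_\xi$. Select a subfamily $\{I\}$ that covers $X_j\cap\gamma_\xi$ with bounded multiplicity. Do the same on $\gamma_{\xi'}$, with radii $r/a'$, to get a family $\{I'\}$. By Lemma~\ref{l:curve}(a), we have $1/a\le C|I|$ on $I$, and the image of $I$ at time $j$ has bounded curvature and length $O(r)$. The same is true for $I'$.

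If a point $x$ in the sum belongs to the pair $(I,I')$, the two images cross at $f^j_\omega x$ at an angle at least $c$. For small $r$ they have no other intersection. So each pair accounts for at most one term. All the intervals are shorter than $e^{-\lambda N/4}$, and the sum in \eqref{e:area} is therefore at most
\[
C\sum_I|I|\sup_Ig\ \sum_{I'}|I'|\sup_{I'}h\le C\int_{\gamma_\xi}g^*\int_{\gamma_{\xi'}}h^* .
\]
Integrating over $\xi$ and $\xi'$ proves the proposition.\qed

\section{Proof of Proposition~\ref{p:tri}}\label{s:tri}
This section concerns only the measure $\mu$. By (F2), for almost every $x$ the law $\nu^s_x$ of $E^s(\cdot,x)$ gives mass at most $Cr^c$ to every interval of directions of length $r$. In particular it has no atoms.

For almost every past there are measurable partitions $\xi_1,\xi_2,\dots$ of $M$ into bounded unstable arcs, such that $\xi_k(x)$ increases to the whole leaf of $x$. They are obtained by iterating a partition subordinate to the unstable leaves \cite{LQ}. The conditional measure on each arc is the normalized measure $du$.

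\subsection{Ergodicity of the laminations}
\begin{lem}\label{l:erg}
For almost every $\omega$, a measurable function on $M$ that is constant on unstable leaves is constant almost everywhere. The same holds for stable leaves.
\end{lem}
\begin{proof}
Take a Pesin block. By absolute continuity, there are $r,c>0$ and a set $P\subset Z$ of positive measure with the following property. At a point of $P$, consider the stable arc of radius $r$ in the affine parameter. Any union of unstable leaves that contains a proportion $1-c$ of this arc has area at least $c$.

Let $Y$ be a union of unstable leaves of $\omega$ with positive area. Almost every $x\in Y$ is a density point of $Y$ in its stable leaf and satisfies $T^{-k}(\omega,x)\in P$ for infinitely many $k$. The dynamics is affine on stable leaves, so for large such $k$ the set $f^{-k}_\omega Y$ contains a proportion $1-c$ of the arc. Thus $\vol(Y)\ge c$.

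The $\sigma$-algebra of such sets is therefore finite mod $0$. The triples $(\omega,x,y)$ with $x$ and $y$ in the same atom form an invariant set of positive measure for the two-point skew product. By (F1) there is only one atom. The stable case is symmetric.
\end{proof}

In particular, \emph{one cannot choose a point measurably on each unstable leaf}. Such a choice would be constant, while a leaf has zero area.

A \emph{parallel length} for a given past is a measurable function $h\colon M\to(0,\infty)$ such that $h(\Phi(u))/|\Phi'(u)|$ is almost everywhere constant on almost every unstable leaf. A similar structure appears in the rigidity theorem of \cite{CD}. By Lemma~\ref{l:erg}, a parallel length is unique up to a constant factor. The dynamics carries parallel lengths to parallel lengths. By ergodicity of $\sigma$, they exist either for almost every past or for almost none.

\subsection{Parallel lengths give (A) or (B)}
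Suppose that parallel lengths exist. Normalize them, for instance by their median, so that they depend measurably on the past $\omega^-$. Let $v_{\omega^-}(x)$ be the unstable vector of length $h(x)$, defined up to sign. By uniqueness, $Df_{\omega_1}$ maps this field to the corresponding field of $\sigma\omega$, multiplied by a factor that depends only on $\omega$. The same is then true of the stable field $w_\omega$ defined by $|v_{\omega^-}\wedge w_\omega|=1$.

We claim that $|w_\omega|$ is a parallel length for the stable leaves. Let $\Psi$ be an affine parametrization of the stable leaf of $z$, with unit speed at $\Psi(0)=x$, and put
\[
q_z(u)=\frac{|w_\omega(\Psi(u))|}{|w_\omega(x)|\,|\Psi'(u)|}.
\]
Then $q_z(u)=q_{T^kz}(\pm\|A^k|_{E^s}\|\,u)$. For almost every $z$, the function $q_z$ is approximately continuous at $0$, with value $1$. By Egorov's theorem this holds uniformly on a set of positive measure. Returns to that set show that $q_z=1$ almost everywhere, which proves the claim.

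By uniqueness again, $w_\omega$ is a constant multiple of a field $w_{\omega^+}$ that depends only on the future. We conclude that
\begin{equation}\label{e:const}
\big(v_{\omega^-}(x)\wedge w_{\omega^+}(x)\big)^2\quad\text{is almost everywhere independent of }x .
\end{equation}

Let $\nu^u_x$ be the law of $E^u(\cdot,x)$. The map $Df_i$ sends its support into the support of $\nu^u_{f_ix}$. So the cardinality of the support is almost everywhere constant, and the support is invariant if it is finite. If the cardinality is one, we have (A). It cannot be two. Indeed, both lines would almost surely differ from $E^s$, so the angle between their images would tend to zero, contrary to Poincar\'e recurrence.

Suppose that the support has at least three points. Then the squares $v_{\omega^-}(x)^{\otimes2}$ span $\mathrm{Sym}^2T_xM$, and so do the squares $w_{\omega^+}(x)^{\otimes2}$. The expression in \eqref{e:const} is a nondegenerate bilinear pairing of these squares. Hence the linear relations among the $w_{\omega^+}(x)^{\otimes2}$ do not depend on $x$.

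Fix a typical $x_0$. For almost every $x$ we get a linear isomorphism that sends $w_{\omega^+}(x_0)^{\otimes2}$ to $w_{\omega^+}(x)^{\otimes2}$ for almost every $\omega^+$. It maps infinitely many points of the conic of squares into the conic of squares, so it maps the first conic onto the second. We obtain a linear map $J_x\colon T_{x_0}M\to T_xM$ with $|\det J_x|=1$ and
\[
J_xE^s(\omega^+,x_0)=E^s(\omega^+,x)\qquad\text{for almost every }\omega^+ .
\]
The norms $\|J_x\|$ are bounded, since otherwise the measures $\nu^s_x=(J_x)_*\nu^s_{x_0}$ would concentrate near single directions.

For a finite composition $g$ of the $f_i$, the action of $J_{gx}^{-1}\,D_xg\,J_x$ on infinitely many stable directions at $x_0$ does not depend on $x$. So this linear map is independent of $x$, up to sign. This gives (B) for almost all $x,y$, and then for all $x,y$ by continuity.

\subsection{Without parallel lengths we have (C)}
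Suppose now that almost no past has a parallel length. We consider only such pasts, for which Lemma~\ref{l:erg} holds as well. Every measurable property of leaves then holds for almost all leaves or for almost none.

\emph{Step 1. Let $\omega,\tilde\omega$ have the same past. If the difference of their templates is a polynomial on almost every leaf, then $E^s(\omega,\cdot)=E^s(\tilde\omega,\cdot)$ almost everywhere.}

The correction $B_\Phi$ depends only on the past, so
\[
\psi=\slope(\Phi',E^s(\omega,\Phi))-\slope(\Phi',E^s(\tilde\omega,\Phi))
\]
is a polynomial. If it is not constant, the mean of its complex roots selects a point on the leaf. If it is a nonzero constant, $|\psi|^{1/2}|\Phi'|$ is a parallel length. Both are impossible, so $\psi=0$.

\emph{Step 2. Almost no template is fixed by an affine map other than the identity.}

The stabilizer is a closed subgroup of the affine group of the leaf. If its translations form a group $b\Z$ with $b\ne0$, then $|b\,\Phi'|$ is a parallel length. If it is nontrivial and contains no nontrivial translation, then it is abelian, and its unique fixed point selects a point on the leaf.

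It remains to exclude that the stabilizer contains all translations. In that case all fourth differences of the template vanish, so the template, being measurable, is a polynomial. This property is $T$-invariant. If it has positive measure, it holds almost everywhere. By Step 1, $E^s$ is then independent of the future, which is false.

\emph{Step 3. Let $\omega,\tilde\omega$ have the same past, and let Step 2 hold on almost every leaf for both. Suppose that on a set of positive area $\tau(\omega,v)$ is a translate of $\tau(\tilde\omega,v)$. Then $E^s(\omega,\cdot)=E^s(\tilde\omega,\cdot)$ almost everywhere.}

The hypothesis is a property of the leaf, so it holds on almost every leaf. The translation $b$ is unique by Step 2. Since $|b\,\Phi'|$ is not a parallel length, $b=0$, and Step 1 applies.

\medskip
Statement (C) concerns a single leaf, on which the second word may depend. To apply Step 3 we must pass from that leaf to a set of positive area.

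\emph{Step 4: the set $Z_0$.} Choose compact sets $K_1\subset K_2\subset\cdots$ in $Z$, with $\mu(K_1)>1/2$ and $\mu(K_l)\to1$, on which Step 2 holds and $E^u$, $\Phi$, $\tau$ are continuous. Write $K_{l,\omega}$ for the fiber of $K_l$ over $\omega$. Let $Z_0$ consist of the points $(\omega,x)$ with the following properties.
\begin{enumerate}
\item Step 2 holds for $\omega$ at $x$ and on almost every leaf, and $\vol(K_{l,\omega})\to1$.
\item The backward orbit visits $K_1$ with frequency $\mu(K_1)$.
\item The conditional measures on $\xi_k(x)$ converge weakly to $\vol$, and their values on each $K_{l,\omega}$ converge to $\vol(K_{l,\omega})$.
\item Let $\Phi(0)=x$, and let $q_k(x)$ be the conditional measure of $\{\Phi(u):|\Phi'(u)|\le|\Phi'(0)|\}$ in $\xi_k(x)$. Then $\limsup q_k(x)>0$.
\item The field $E^s(\omega,\cdot)$ on $M$ is approximately continuous at $x$ and at almost every point of its unstable leaf.
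\end{enumerate}
Each property holds almost everywhere. For (3), use the reverse martingale theorem and Lemma~\ref{l:erg}. For (4), note that $q_k(x)$ is the distribution function of $|\Phi'|$ on the arc, evaluated at its value at $x$. So $\vol(q_k\le t)\le t$ for all $t$, and Fatou's lemma applies.

\emph{Step 5: proof of (C).} Let $z=(\omega,x)$, $\tilde z=(\tilde\omega,\tilde x)$, $v$ and $\tilde v$ be as in (C). Write $\Phi=\Phi_v$ and $\tilde v=\kappa\,\Phi'(b)$.

By (2), there are arbitrarily large $k$ with $T^{-k}z,T^{-k}\tilde z\in K_1$. Along a subsequence both points converge to the same $(\omega_\infty,x_\infty)\in K_1$. After division by $|A^{-k}v|$, the vectors $A^{-k}v$ and $A^{-k}\tilde v$ converge to $v_\infty$ and $\kappa v_\infty$. By \eqref{e:equiv} and continuity, $\tau(\omega_\infty,v_\infty)=\tau(\omega_\infty,\kappa v_\infty)$. Step 2 gives $\kappa=1$. Thus, in the parametrization $\Phi$, the templates of $\omega$ and $\tilde\omega$ differ by the translation $b$.

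Let $q=\limsup q_k(x)$. Choose $l$ so that $K_{l,\omega}$ and $K_{l,\tilde\omega}$ both have area greater than $1-q/4$, and put
\[
Y=\{\Phi(u):|\Phi'(u)|\le|v|\}\cap K_{l,\omega}\cap K_{l,\tilde\omega}.
\]
For large $k$ we have $\xi_k(x)=\xi_k(\tilde x)$. By (3) and (4), the conditional measure of $Y$ in this arc is at least $q/2$ for infinitely many $k$. By weak convergence, $\vol(\overline Y)\ge q/2$.

At each point of $Y$, the two templates of a unit unstable vector differ by a translation of size at most $|b||v|$. By continuity on $K_l$, the same holds on $\overline Y$. Step 3 now shows that the stable fields of $\omega$ and $\tilde\omega$ agree almost everywhere on $M$. By (5) they agree almost everywhere on our leaf, so the two templates coincide there. Step 2 then gives $b=0$, that is, $x=\tilde x$. Finally (5) gives $E^s(\omega,x)=E^s(\tilde\omega,x)$.\qed

\section{Proof of Proposition~\ref{p:cancel}}\label{s:cancel}
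We use compact sets $K^+\subset Z_0$ and $K^-\subset Z$ on which $E^u$, $E^s$ and both templates are defined and continuous. We also require that almost every point on the stable and unstable leaves of their points be Lyapunov regular. Such sets exist with measure arbitrarily close to one. Given also a constant $C_*$, let $\cR$ be the set of pairs $((\omega,x),(\omega',x'))\in K^+\times K^-$ such that
\[
\tau(\omega,v)=\tau^-(\omega',v')
\]
for some unstable vector $v$ at $x$ and stable vector $v'$ at $x'$ with $|v|=1$ and $1\le|v'|\le C_*$. The set $\cR$ is compact. On $Z\times Z$ we use the maximum metric.

We show that a cancellation produces many pairs near $\cR$, and that independent words rarely do.

\subsection{Cancellations force templates to agree}
For a unit vector with $a_i=|A^iv|$, $i\in\Z$, and a time $j\ge0$, let $j'$ be the least $i\ge0$ with $a_{-i}\ge\max_{0\le k\le j}a_k$. The map $j\mapsto j'$ is nondecreasing.

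\begin{lem}\label{l:match}
Let $\theta_1=\theta_0/1000$. There are $K^\pm,C_*,H,H'$ such that for every $\eps>0$ there is $\delta>0$ with the following property. Let $\omega\in\Sigma$, let $\gamma$ be a coordinate curve, and let $E$ be a set of parameters of length at least $e^{-\delta N}$. Suppose that for each $t\in E$:
\begin{itemize}
\item $\gamma'(t)$ is forward and backward $(\delta,N)$-typical at $z_t=(\omega,\gamma(t))$;
\item some unit vector $w_t$ satisfies $|A^{\pm N}(z_t)w_t|\le e^{-(\lambda-\delta)N}$.
\end{itemize}
Then, for all but a proportion $\theta_1$ of the pairs $(t,j)\in E\times[0,N/2]$, the time $j$ is $H$-tempered on $[0,N]$, the time $j'$ is backward $H'$-tempered on $[0,N]$, and $(T^jz_t,T^{-j'}z_t)$ is within $\eps$ of $\cR$.
\end{lem}
\begin{proof}
Let $\nu$ be the normalized length on $E$, and choose $w_t$ measurably. Take $H$ from Lemma~\ref{l:temp} with $\theta=\theta_1/100$. That lemma implies $|\ln a_i-\lambda|i||\le2H+2\eps_0N$ for $|i|\le N$, so $j'\le0.6N$. If $j$ is $H$-tempered, then
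\begin{equation}\label{e:ratio}
1\le a_{-j'}/a_j\le C_*:=e^{H+\Lambda}.
\end{equation}
On $H$-tempered times, the maps $j\mapsto j'$ and $j\mapsto\lfloor\log_2a_j\rfloor$ are therefore at most $C_H$-to-one. Put $\theta_2=\theta_1/(100C_H)$. Take $H'$ from Lemma~\ref{l:temp} with $\theta=\theta_2$, and choose $K^\pm$ of measure greater than $1-\theta_2$.

By the second part of Lemma~\ref{l:temp}, we can fix integers $k_1<k_2<\cdots$ with the following property. For each $i$, if $\delta$ is small enough, the sets
\[
E^\pm_{j,i}=\{t\in E:\ |A^{\pm(j+k_i)}w_t|>|A^{\pm j}w_t|\}
\]
satisfy $\sum_{j\le0.6N}\nu(E^\pm_{j,i})\le4^{-i}\theta_2N$.

Let $\nu_{t,j}$ be the image of $\nu$ under $t'\mapsto a_j(t)(t'-t)$, normalized to give $[-1,1]$ mass $2$. Fix a metric for the vague topology. For an integer $Q$, call $(t,j)$ \emph{$Q$-good} if:
\begin{enumerate}
\item $j,j'\ge Q$, and these times are tempered with constants $H$ and $H'$;
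\item $T^jz_t$ is within $1/Q$ of $K^+$, and $T^{-j'}z_t$ is within $1/Q$ of $K^-$;
\item for $i\le Q$, the sets $E^+_{j,i}$ and $E^-_{j',i}$ have relative $\nu$-measure at most $2^{-i}$ in every interval centered at $t$;
\item $\nu_{t,j}$ is within $1/Q$ of Lebesgue measure.
\end{enumerate}

\emph{For fixed $Q$ and small $\delta$, all but a proportion $\theta_1$ of the pairs are $Q$-good.} Conditions (1)--(3) fail for a proportion at most $\theta_1/2$. This follows from the choices above, from equidistribution, and, for (3), from the weak type maximal inequality for measures on $\R$.

For (4) we average entropy over scales, as in \cite{HS}. Fix a large even integer $q$. Call a dyadic interval \emph{balanced} if each of its $2^q$ dyadic subintervals $q$ generations below has relative $\nu$-measure $2^{-q}$, up to a factor $1\pm1/q$. The relative entropy of $\nu$ with respect to length on $[0,1]$ is at most $\delta N$. By the chain rule and Pinsker's inequality, the mean number of unbalanced intervals containing $t$ is at most $C_q\delta N$.

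In a balanced interval $I$, the points within $2^{-q/4}|I|$ of the endpoints have relative measure at most $C2^{-q/4}$. Now consider the interval containing $t$ of generation $\lfloor\log_2a_j\rfloor-q/2\le2\Lambda N$. If it is balanced and $t$ is not that close to its endpoints, then (4) holds, provided $q$ is large in terms of $Q$. Among pairs with $j$ tempered, the exceptions form a proportion at most $CC_H(C_q\delta+2^{-q/4})$. Choose $q$ large and then $\delta$ small.

\emph{For large $Q$, every $Q$-good pair is within $\eps$ of $\cR$.} Otherwise, take a sequence of counterexamples with $Q\to\infty$. Pass to a subsequence along which $T^jz_t\to z^+\in K^+$ and $T^{-j'}z_t\to z^-\in K^-$. Put
\[
\Gamma^+(u)=f^j_\omega\gamma(t+u/a_j),\qquad\Gamma^-(u)=f^{-j'}_\omega\gamma(t+u/a_j).
\]
By \eqref{e:conv} and \eqref{e:ratio}, we may assume that these curves converge to affine parametrizations $\Phi^+$ of $W^u(z^+)$ and $\Phi^-$ of $W^s(z^-)$. Their initial speeds are $1$ and a number in $[1,C_*]$.

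For $t+u/a_j\in E$, let $V^\pm(u)$ be the images at $\Gamma^\pm(u)$ of the line spanned by $w_{t+u/a_j}$. This line is transverse to $\gamma$, since it is contracted while $\gamma'$ is expanded. Apply \eqref{e:slope} in both time directions. The right sides are the same, so
\begin{equation}\label{e:same}
\slope\big((\Gamma^+)',V^+\big)-B_{\Gamma^+}=\slope\big((\Gamma^-)',V^-\big)-B_{\Gamma^-}\qquad\nu_{t,j}\text{-almost everywhere}.
\end{equation}

Take a limit of the joint distributions of $(u,V^+,V^-)$ under $\nu_{t,j}$. By (4), its first marginal is Lebesgue measure. By (3) and the Borel--Cantelli lemma, almost every limiting line $V^+$ is not expanded by the first $k_i$ maps of the word of $z^+$, for all large $i$. So it is the stable direction at $\Phi^+(u)$. In the same way, $V^-$ is the unstable direction at $\Phi^-(u)$.

After we subtract their Taylor polynomials of degree two at $0$, the functions $B_{\Gamma^\pm}$ converge locally uniformly to representatives of $B_{\Phi^\pm}$. The two sides of \eqref{e:same} then differ by a polynomial $P\in\mathcal Q$. The distribution of $(u,P(u))$ converges to that of $(u,\tau(u)-\tau^-(u))$, where $\tau$ and $\tau^-$ represent the templates along $\Phi^+$ and $\Phi^-$. These functions are finite almost everywhere. So the polynomials $P$ are bounded at three separated points, and a subsequence converges. Hence $\tau-\tau^-\in\mathcal Q$ and $(z^+,z^-)\in\cR$, a contradiction.
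\end{proof}

\subsection{Independent words rarely agree}
Fix $\cR$ as in Lemma~\ref{l:match}. For an integer $\ell$ put $\ell'=\lfloor(1+\theta_0)\ell\rfloor$. We say that $z$ \emph{$(\eps,\ell)$-matches} $z'$ if there are a set $\mathcal J$ containing all but $\theta_0\ell$ integers of $[0,\ell]$, and a nondecreasing map $\iota\colon\mathcal J\to[0,\ell']$, such that $(T^jz,T^{-\iota(j)}z')$ is within $\eps$ of $\cR$ for all $j\in\mathcal J$.

\begin{lem}\label{l:count}
Assume (C). There are $\eps,\delta_1>0$ such that the following holds for all large $\ell$ and every $\omega'\in\Sigma$. Consider the $(\delta_1,\ell)$-typical points $z$ that $(\eps,\ell)$-match some backward $(\delta_1,\ell')$-equidistributed point $(\omega',y)$, $y\in M$. They form a set of $\mu$-measure at most $e^{-c_0\ell/2}$.
\end{lem}
\begin{proof}
Take $H_1$ from Lemma~\ref{l:temp} with $\theta=\theta_0$. Let $k$ be a large integer, such that in particular $\|A^k|_{E^s}\|\le1$ on $K^+$.

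\emph{Choice of $\eps$.} Let $z=(\omega,\gamma(t))$ and $\tilde z=(\tilde\omega,\gamma(\tilde t))$ lie on one coordinate curve, and let $j\ge1/\eps$. Suppose that:
\begin{itemize}
\item $\omega$ and $\tilde\omega$ agree on $[1,j]$;
\item $j$ is $H_1$-tempered for $\gamma'(t)$ at $z$, and $a_j|t-\tilde t|\le2e^{2\Lambda k}$;
\item $T^jz$ and $T^j\tilde z$ are within $\eps$ of points $z_1$ and $z_2$, where $(z_1,z_1'),(z_2,z_2')\in\cR$ and $\dist(z_1',z_2')\le3\eps$.
\end{itemize}
We claim that, as $\eps\to0$, uniformly,
\begin{equation}\label{e:sync}
a_j|t-\tilde t|\to0\qquad\text{and}\qquad\dist(E^s(z_1),E^s(z_2))\to0 ,
\end{equation}
where the distance is taken in the projectivized tangent bundle. Indeed, pass to a limit along a sequence with $\eps\to0$. The limits of $z_1$ and $z_2$ lie in $K^+$ and have the same past. By \eqref{e:conv} their base points are $\Phi(0)$ and $\Phi(b)$ on one unstable leaf, where $b=\lim a_j(\tilde t-t)$. Both are related by $\cR$ to the same point of $K^-$, so their templates agree for suitable unstable vectors. Now (C) gives $b=0$ and equality of the stable directions.

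Fix $\eps$ so small that the three hypotheses imply the following. First, $a_j|t-\tilde t|\le e^{-H_1}$. Second, every composition of $k$ maps stretches $E^s(z_1)$ and $E^s(z_2)$ by factors whose ratio lies in $[1/2,2]$. We also require that $\eps$-close points of $Z$ share the symbols $1,\dots,k$.

\emph{Counting the points $y$.} Take a finite partition of $M$ into sets of diameter less than $\eps$ with null boundaries. By Ruelle's inequality for random maps \cite{LQ}, for a large $q$ the backward $q$-name of $x$ has entropy at most $(\lambda+\theta_0/3)q$, conditionally on $\omega$. Let $P_\omega$ be the average of the conditional law of this name and the uniform law on names. The function $-\ln P_\omega(\text{name of }x)$ on $Z$ is bounded and $\mu$-almost everywhere continuous, with integral at most $(\lambda+\theta_0/2)q$.

If $\delta_1$ is small, its average along a backward $(\delta_1,\ell')$-equidistributed segment is at most $(\lambda+2\theta_0/3)q$. Its sum over some residue class mod $q$ is then at most $(\lambda+2\theta_0/3)\ell'$. For a fixed word, the products of the probabilities $P$ over consecutive blocks sum to one. So the admissible points $y$ have at most
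\begin{equation}\label{e:names}
e^{(\lambda+\theta_0)\ell'}\le e^{(\lambda+3\Lambda\theta_0)\ell}
\end{equation}
different backward names on $[0,\ell']$. Fix one name. The corresponding orbits stay $\eps$-close to each other.

\emph{Counting the points $z$.} By Fubini's theorem, we may restrict to points $(\omega,\gamma(t))$ on one coordinate curve for which $\gamma'(t)$ is $(2\delta_1,\ell)$-typical. Call a time $j$ \emph{good} if $j\in\mathcal J$, $j\ge1/\eps$, and $j$ is $H_1$-tempered. For some $j_0\in[0,k)$, all but a proportion $3\theta_0$ of the times $j_i=j_0+ik\le\ell$ are good.

Record $j_0$, the set of good $j_i$, the values $\iota(j_i)$ at good times, and the integers $l_i=\lfloor\log_2\max_{j\le j_i}a_j\rfloor$. Since $\iota$ is monotone and $0\le l_{i+1}-l_i\le2\Lambda k$, there are at most $e^{C\ell(\ln k)/k}$ possible records. Let $X$ be the set of pairs $(\omega,t)$ with a given record.

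A \emph{cell} of level $i$ is the product of a cylinder fixing $\omega_1,\dots,\omega_{j_i}$ and a dyadic interval of length $2^{-l_i}$. Let $m_i$ be the sum of the probabilities of the cylinders, over all cells of level $i$ that meet $X$. Then $m_0\le e^{2\Lambda k}$ and $m_{i+1}\le e^{2\Lambda k}m_i$. We claim that
\begin{equation}\label{e:gain}
m_{i+1}\le Ce^{-c_0k}m_i\qquad\text{if }j_i\text{ and }j_{i+1}\text{ are both good},
\end{equation}
with $C$ independent of $k$.

Fix a point of $X$ in a cell of level $i$, and let $z_1\in K^+$ be its approximating point at time $j_i$. Any point of $X$ in this cell satisfies, together with the fixed one, the hypotheses of \eqref{e:sync} at time $j_i$. Its next $k$ maps do not expand $E^s(z_2)$, so they stretch the fixed direction $E^s(z_1)$ by at most $2$. By Lemma~\ref{l:ld}(c), such continuations have total probability at most $Ce^{-c_0k}$.

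Next, two points of $X$ in the cell with the same continuation satisfy the hypotheses of \eqref{e:sync} at time $j_{i+1}$. Their parameters differ by at most $e^{-H_1}/a_{j_{i+1}}\le2^{-l_{i+1}}$. So each continuation gives at most two cells of level $i+1$. This proves \eqref{e:gain}.

Estimate \eqref{e:gain} applies to all but a proportion $7\theta_0$ of the steps. At the last level, $2^{-l_i}\le e^{-(\lambda-3\delta_1)\ell}$, and the measure of $X$ is at most $2^{-l_i}m_i$. Multiply by the number of records and by \eqref{e:names}. The total measure is at most
\[
\exp\Big(\ell\big(-c_0+25\Lambda\theta_0+3\delta_1+C(\ln k)/k\big)\Big).
\]
By the choice of $\theta_0$, this is less than $e^{-c_0\ell/2}$ when $k$ is large and $\delta_1$ is small.
\end{proof}

\subsection{End of the proof}
Take $\eps,\delta_1$ from Lemma~\ref{l:count}, and put $\ell=\lfloor n/30\rfloor$. Let $\cB_n$ be the set of $z=(\omega,x)$, with $\omega$ being $n$-periodic, for which one of the following holds:
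\begin{enumerate}
\item $z$ is not $(\delta_1/2,\ell)$-typical, or is not backward $(\delta_1/2,\ell')$-equidistributed;
\item $z$ is $(\delta_1/2,\ell)$-typical and $(\eps/2,\ell)$-matches a backward $(\delta_1/2,\ell')$-equidistributed point $(\sigma^b\omega,y)$, for some $y\in M$ and $n/4\le b\le3n/4$.
\end{enumerate}
The $e^{-3\Lambda n}$-neighborhood of the first set is rare by Lemma~\ref{l:ld}. For the second set, fix $b$. The symbols of $\omega$ on $[-\ell,2\ell]$ and those of $\sigma^b\omega$ on $[-3\ell,\ell]$ occupy disjoint positions mod $n$. Extend them to two independent Bernoulli words. This replacement, and a displacement of $x$ by $e^{-3\Lambda n}$, change all the quantities in (2) by $o(1)$. So Lemma~\ref{l:count} bounds the measure of the neighborhood of the second set by $ne^{-c_0\ell/2}$.

Suppose that the set in Proposition~\ref{p:cancel} has area greater than $Ce^{-\delta N}$, with $C$ large. At each of its points $\|A^{\pm N}\|\ge e^{(\lambda-\delta)N}$. By Fubini's theorem, it meets some coordinate curve in a set $E$ that satisfies the hypotheses of Lemma~\ref{l:match}, with a constant multiple of $\delta$ in place of $\delta$. For small $\delta$ we can apply that lemma with $\eps/2$.

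Call $j$ \emph{fine} for $t\in E$ if the conclusions of Lemma~\ref{l:match} hold and neither $T^jz_t$ nor $T^{-j'}z_t$ lies in $\cB_n$. The map $j\mapsto j'$ is boundedly many-to-one on tempered times. So, for small $\delta$, there is $t$ for which all but a proportion $2\theta_1$ of the times in $[0,N/2]$ are fine. Since $N\ge n^2$, some interval $I$ of length $2n$ contains at most $\theta_0\ell$ times that are not fine.

By \eqref{e:temp} and \eqref{e:ratio}, fine times $j_1<j_2$ satisfy
\[
\big|(j_2'-j_1')-(j_2-j_1)\big|\le\tfrac12\theta_0(j_2-j_1)+C .
\]
As $j$ runs through the fine times in the first half of $I$, the sum $j+j'$ thus increases by more than $n$, in steps smaller than $n/10$. For one of these times, $b\equiv-j-j'\pmod n$ lies in $[n/4,3n/4]$.

The word of $T^{-j'}z_t$ is the shift by $b$ of the word of $T^jz_t$. The fine times in $[j,j+\ell]$ show that $T^jz_t$ $(\eps/2,\ell)$-matches $T^{-j'}z_t$. Neither point satisfies (1), so $T^jz_t$ satisfies (2). This contradicts $T^jz_t\notin\cB_n$ and proves Proposition~\ref{p:cancel}.\qed

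\appendix
\section{}\label{app}
\begin{proof}[Proof of Lemma~\ref{l:ld}]
(a) It suffices to bound the deviations of Birkhoff averages for a dense set of continuous functions. First let $g$ be a smooth function on $M$ with zero mean. By (F1), $\mathcal G^k\phi\to\int\phi\,d\vol$ weakly in $L^2$ for every $\phi$. Together with (F4), this shows that $1$ is a simple eigenvalue of $\mathcal G$ on the Sobolev space, and that the rest of the spectrum lies in a smaller disc. The analytic perturbation $e^{tg}\mathcal G$ then has leading eigenvalue $1+O(t^2)$. So for small $t$,
\[
\int\exp\Big(t\sum_{j<k}g\circ T^j\Big)\,d\mu=\int(e^{tg}\mathcal G)^k1\,d\vol\le Ce^{Ct^2k},
\]
and Chebyshev's inequality gives the claim for $g$.

Next let $g$ be smooth in $x$ and depend on $\omega_1,\dots,\omega_q$. Along each residue class mod $q$, the terms $(g-\int g\,d\PP)\circ T^j$ are bounded martingale differences. Azuma's inequality reduces the claim to the previous case. Functions of finitely many arbitrary symbols reduce to this case after composition with a power of $T$.

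(b) Choose a large $q$ with $\int\ln\|A^q\|\,d\mu\le(\lambda+\eps/2)q$. Then $\ln\|A^k\|\le\frac1q\sum_{j<k}\ln\|A^q\circ T^j\|+Cq$, and (a) gives the upper bound.

For the lower bound let $g(x)=\int\ln\|A^q(\omega,x)\|\,d\PP$, so that $\int g\,d\vol\ge\lambda q$. By (F2), for large $q$ we have $\int\ln|A^q(\omega,x)w|\,d\PP\ge g(x)-\eps q/2$ for every unit vector $w$ at every $x$. Write $\ln a_k=\frac1q\sum_{j<k}\ln(a_{j+q}/a_j)+O(q)$. Apply Azuma's inequality along residue classes mod $q$, and then apply (a) to $g$.

(c) This is Azuma's inequality for blocks of $n_0$ maps, together with \eqref{e:eoa}.

The events used in (a) and (b) involve $k+O(1)$ consecutive symbols. For large $n\ge2k$ they have the same measure under $\mu_n$ as under $\mu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:temp}]
Consider the empirical measures of $(\delta,N)$-typical vectors on the projectivized tangent bundle over $Z$. As $\delta\to0$, any limit is invariant, projects to $\mu$, and has mean logarithmic expansion at least $\lambda$. So it is the lift of $\mu$ to $E^u$.

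Given $\theta'>0$, choose $k$ such that the open set $\{|\ln a_k-\lambda k|<\eps_0k/2\}$ has measure greater than $1-\theta'$ for this lift. For small $\delta$, the orbit is outside this set at no more than $2\theta'N$ times. If $\theta'$ is small, the discrete maximal inequality shows that, for all but $\theta N$ times $j$, these exceptional times have frequency at most $\eps_0/(4\Lambda)$ in every subinterval of $[0,N]$ containing $j$. For $i>j$ we have $\ln(a_i/a_j)=\frac1k\sum_{j\le l<i}\ln(a_{l+k}/a_l)+O(\Lambda k)$, and similarly for $i<j$. This gives \eqref{e:temp} with $H=C\Lambda k$. For contracted vectors, replace $E^u$ by $E^s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:curve}]
By \eqref{e:temp}, $|\gamma_i'(0)|=a_i/a_j$ lies between $r_i/\Theta_i$ and $r_i\Theta_i$. Let $A_{l,i}$ be the derivative from time $l$ to time $i\ge l$ along the orbit of $z$. In orthonormal frames adapted to the vectors $\gamma_l'(0)$, the one-step matrices are triangular, with diagonal entries $(a_{l+1}/a_l)^{\pm1}$ and a bounded corner entry. Therefore
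\begin{equation}\label{e:norm}
\|A_{l,i}\|\le C\sum_{l\le k\le i}\frac{a_ia_l}{a_k^2}\le C\Theta_l^4\,\frac{r_i}{r_l}.
\end{equation}
In exponential charts along the orbit, $\gamma_{l+1}=A_{l,l+1}\gamma_l+Q_l(\gamma_l)$, where $Q_l$ has bounded $C^5$ norm and $Q_l(0)=0$, $DQ_l(0)=0$. Hence
\begin{equation}\label{e:duhamel}
\gamma_i=A_{0,i}\gamma_0+\sum_{l<i}A_{l+1,i}\,Q_l(\gamma_l).
\end{equation}
Since $\eps_0\le10^{-4}\lambda$, every sum $\sum_{l\le i}\Theta_l^ar_l^b$ with $a\le30$ and $b\ge1$ is at most a constant times its last term.

(a) We use induction on $p$ and, for each $p$, induction on $i$. The first inequality of the lemma is proved together with the case $p=2$, and it implies the case $p=1$. If the bounds hold at a time $l<i$, the chain rule gives, for $p\ge2$,
\[
|(Q_l\circ\gamma_l)^{(p)}|\le C|u|\Theta_lr_l\,|\gamma_l^{(p)}|+C\Theta_l^{5p-8}r_l^p .
\]
The last constant involves only derivatives of order less than $p$, and the last term also bounds $|\gamma_0^{(p)}|$ when $l=0$. Let $M_l$ be the supremum of $|\gamma_l^{(p)}|/(\Theta_l^{5p-4}r_l^p)$ on $[-|u|,|u|]$. By \eqref{e:norm} and \eqref{e:duhamel},
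\[
M_i\le C+C|u|\Theta_i^5r_i\max_{l<i}M_l .
\]
For small $c$ this keeps $M_i$ bounded. The case $p=2$ gives $|\gamma_i'(u)-\gamma_i'(0)|\le C|u|\Theta_i^6r_i^2\le r_i/(2\Theta_i)$, which closes the induction.

(b) Index the images $\tilde\gamma_i$ of $\tilde\gamma$ by the same times as those of $\gamma$, and put $\Theta=\Theta_{j-k}$. Since area is preserved, $|\Gamma'(0)\wedge\tilde\Gamma'(0)|\le\Theta^2e^{-2\lambda k}$. Orient $\tilde\gamma$ so that these unit vectors differ by at most twice that amount.

Let $\Delta_i=\gamma_i-\tilde\gamma_i$ and $i_0=j-\lfloor k/2\rfloor$. By \eqref{e:norm}, $|\Delta_{i_0}'(0)|\le C\Theta^6e^{-3\lambda k/2}$. With the bound on second derivatives from (a), we get $|\Delta_{i_0}(u)|\le C\Theta^6e^{-\lambda k}$ for $|u|\le u_H$. Now use \eqref{e:duhamel} starting at time $i_0$, together with $|Q_l(\gamma_l)-Q_l(\tilde\gamma_l)|\le C|u|\Theta_lr_l|\Delta_l|$. This gives
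\[
\frac{|\Delta_i|}{r_i}\le C\Theta^4\frac{|\Delta_{i_0}|}{r_{i_0}}+\frac12\max_{i_0\le l<i}\frac{|\Delta_l|}{r_l}.
\]
Hence $|\Delta_j|\le C\Theta^{10}e^{-\lambda k/2}\le Ce^{10H-\lambda k/3}$.
\end{proof}

\begin{thebibliography}{dWD2}
\bibitem[BP]{BP} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem[BT]{BT} P.~Berger and D.~Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).
\bibitem[BXY]{BXY} A.~Blumenthal, J.~Xue and L.-S.~Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).
\bibitem[BRH]{BRH} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem[CD]{CD} S.~Cantat and C.~Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).
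\bibitem[Ch]{Ch} P.~N.~Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.
\bibitem[dWD]{dWD} J.~DeWitt and D.~Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, arXiv:2410.08445.
\bibitem[dWD2]{dWD2} J.~DeWitt and D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem[DFO]{DFO} D.~Dolgopyat, B.~Fayad and A.~Okunev, \emph{Long-time stochasticity for periodic iterations of random surface maps}, arXiv:2610.42083.
\bibitem[DK]{DK} D.~Dolgopyat and R.~Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).
\bibitem[HS]{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem[HK]{HK} S.~Hurder and A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).
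\bibitem[KS]{KS} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).
\bibitem[Ka]{Ka} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).
\bibitem[LQ]{LQ} P.-D.~Liu and M.~Qian, \emph{Smooth ergodic theory of random dynamical systems}, Lecture Notes in Math. 1606, Springer, 1995.
\bibitem[OA]{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem[Pe]{Pe} Ya.~Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem[Po]{Po} R.~Potrie, \emph{A remark on uniform expansion}, Rev. Un. Mat. Argentina 64 (2022).
\bibitem[Sl]{Sl} S.~Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.
\bibitem[Ts]{Ts} M.~Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).
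\bibitem[TZ]{TZ} M.~Tsujii and Z.~Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\end{thebibliography}

\end{document}
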